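\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Exact transport and dimension laws on the first supercritical stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spreading of wave packets at all large times, and the scaling of spectral measures at all small scales, for analytic quasi-periodic Schr\"odinger operators on the first supercritical stratum. The result holds for every irrational frequency and almost every phase, with no symmetry assumption. In particular, the packing dimension and all upper transport exponents equal $\max(0,1-L/\beta(\omega))$. This appears to be new even for the almost Mathieu operator. On a stratum of acceleration $\kappa$ we prove the optimal two-sided bounds $1-L/\beta$ and $1-L/(\kappa\beta)$. The lower bound holds for all Lipschitz potentials, all phases and any number of frequencies.
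\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the operators
\begin{equation}\label{def:H}
(H\phi)_m=(H_{\omega,\theta}\phi)_m=\phi_{m+1}+\phi_{m-1}+v(\theta+m\omega)\phi_m
\end{equation}
on $\ell^2(\Z)$. Unless stated otherwise, $v$ is real analytic on $\T$ and $\omega$ is irrational. Let $\Sigma$ be the spectrum, $L(E)$ the Lyapunov exponent, $\kappa(E)$ Avila's acceleration, and
\[
\beta=\beta(\omega):=\limsup_{q\to\infty}\frac{-\log\|q\omega\|}{q},
\]
where $\|\cdot\|$ is the distance to the integers. The \emph{first supercritical stratum} is
\[
\mathcal S_1:=\{E\in\Sigma:\ L(E)>0,\ \kappa(E)=1\}.
\]
For almost every phase, its spectral type changes from pure point to singular continuous when $L$ drops below $\beta$ \cite{AYZ,JL,Han,GJ}. Our aim is to find out how a particle moves, and how singular the spectral measure is, throughout this transition.

Let $\mu_\theta$ be the sum of the spectral measures of $\delta_0$ and $\delta_{-1}$. For $p>0$ and $f\in C_c^\infty(\R)$ put
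\[
\mathcal M_{p,f}(T):=\frac1T\int_0^T\sum_{a\in\{-1,0\}}\sum_{m\in\Z}(1+|m|)^p\,\big|\langle\delta_m,e^{-itH}f(H)\delta_a\rangle\big|^2\,dt .
\]
Let $\Sigma_f$ be the closure of $\{E\in\Sigma: f(E)\ne0\}$, which we assume nonempty. Both $\mu_\theta$ and $\mathcal M_{p,f}$ turn out to be governed by the arithmetic function
\begin{equation}\label{def:X}
X_\Lambda(T):=\max\Big\{1,\ \sup_{q\ge1}\ e^{-\Lambda q}\min\big(T,\|q\omega\|^{-1}\big)\Big\},\qquad \Lambda>0,\ T\ge1 .
\end{equation}

Our main result is as follows.

\begin{theorem}\label{thm:main}
For almost every $\theta$, the following asymptotics hold as $T\to\infty$.
\begin{enumerate}
\item[(a)] For $\mu_\theta$-almost every $E\in\mathcal S_1$,
\[
\mu_\theta\big([E-T^{-1},E+T^{-1}]\big)=\frac{T^{o(1)}}{X_{L(E)}(T)}.
\]
\item[(b)] If $\Sigma_f\subset\mathcal S_1$ and $\Lambda=\min_{\Sigma_f}L$, then for every $p>0$,
\[
\mathcal M_{p,f}(T)=T^{o(1)}\,X_\Lambda(T)^p .
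\]
\end{enumerate}
If $v$ is even, (a) and (b) hold for every $\theta$ in
\[
\Theta:=\Big\{\theta\in\T:\ \limsup_{|k|\to\infty}\frac{-\log\|2\theta+k\omega\|}{|k|}=0\Big\}.
\]
\end{theorem}

The set $\Theta$ is the one for which localization is proved in \cite{Han}. Recall that the packing dimension of a measure is the essential supremum of its upper local dimension. Write $x_+=\max(x,0)$. Theorem \ref{thm:main} and Lemma \ref{lem:X} below give the following.

\begin{corollary}\label{cor:main}
In the setting of Theorem \ref{thm:main},
\[
\limsup_{\eta\to0}\frac{\log\mu_\theta([E-\eta,E+\eta])}{\log\eta}=\Big(1-\frac{L(E)}{\beta}\Big)_+,\qquad
\limsup_{T\to\infty}\frac{\log\mathcal M_{p,f}(T)}{p\log T}=\Big(1-\frac{\Lambda}{\beta}\Big)_+ ,
\]
and both lower limits are zero. For the almost Mathieu operator, $v=2\lambda\cos2\pi\theta$ with $\lambda>1$, and for $\theta\in\Theta$, the packing dimension of $\mu_\theta$ and the upper transport exponents of all orders equal
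\[
\Big(1-\frac{\log\lambda}{\beta(\omega)}\Big)_+ .
\]
\end{corollary}

Thus the arithmetic transition is continuous, and the exponents vanish linearly at $L=\beta$.

Theorem \ref{thm:main} is the case where two more general bounds meet. The first covers all supercritical strata.

\begin{theorem}\label{thm:upper}
For almost every $\theta$, the following hold as $T\to\infty$.
\begin{enumerate}
\item[(a)] For $\mu_\theta$-almost every $E$ with $L(E)>0$,
\[
\mu_\theta\big([E-T^{-1},E+T^{-1}]\big)\ge \frac{T^{-o(1)}}{X_{L(E)/\kappa(E)}(T)}.
\]
\item[(b)] If $L>0$ on $\Sigma_f$ and $\Lambda=\inf_{\Sigma_f}L/\kappa$, then $\mathcal M_{p,f}(T)\le T^{o(1)}X_\Lambda(T)^p$ for every $p>0$.
\end{enumerate}
If $v$ is even, every $\theta\in\Theta$ satisfies (a) on $\mathcal S_1$, and satisfies (b) when $\Sigma_f\subset\mathcal S_1$.
\end{theorem}

The second needs neither analyticity nor any condition on the phase. In it, $\|q\omega\|$ is the distance to $\Z^d$.

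\begin{theorem}\label{thm:lower}
Let $v$ be Lipschitz on $\T^d$, $d\ge1$, and let $1,\omega_1,\dots,\omega_d$ be rationally independent. For every $\theta\in\T^d$ the following hold.
\begin{enumerate}
\item[(a)] For $\mu_\theta$-almost every $E$ and every $\Lambda>L(E)$ there is $C$ such that
\[
\mu_\theta\big([E-T^{-1},E+T^{-1}]\big)\le C/X_\Lambda(T)\quad\text{for all }T\ge1 .
\]
\item[(b)] If $f(E)\neq0$ and $L(E)<\Lambda$ for some $E\in\Sigma$, then for every $p>0$ there is $c>0$ such that $\mathcal M_{p,f}(T)\ge cX_\Lambda(T)^p$ for all $T\ge1$.
\end{enumerate}
\end{theorem}

\begin{remark}
For every analytic $v$ and almost every $\theta$, the upper local dimension at $\mu_\theta$-almost every $E$ with $L(E)>0$ therefore lies between $(1-L/\beta)_+$ and $(1-L/(\kappa\beta))_+$. Neither bound can be improved in terms of $L$, $\kappa$ and $\beta$ alone.

To see this, let $v=2\lambda\cos2\pi k\theta$ with $\lambda>1$. Then $\kappa=k$ on $\Sigma$, and \eqref{def:H} is the almost Mathieu operator with frequency $k\omega$. By Corollary \ref{cor:main} the dimension is $(1-L/\beta(k\omega))_+$. If all continued fraction denominators of $\omega$ are coprime to $k$, then $\beta(k\omega)=\beta(\omega)$. If $\beta(\omega)$ is attained along denominators divisible by $k$, then $\beta(k\omega)=k\beta(\omega)$.

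We do not determine the exact value for a given potential on a higher stratum, nor at the exceptional phases.
\end{remark}

\subsection{Dimension and transport at positive Lyapunov exponent}
Earlier work gives the extreme values of these exponents, and one-sided estimates in between.
\begin{itemize}
\item Positivity of $L$ forces zero Hausdorff dimension \cite{JLa,Si}. Damanik and Tcheremchantsev \cite{DT} and Jitomirskaya and Mavi \cite{JM} showed that it also forces the lower transport exponents to vanish, and the upper ones as well under a weak Diophantine condition. The lower limits in Corollary \ref{cor:main} are thus not new.

\item Last \cite{La} found that extremely Liouville frequencies produce almost ballistic motion along a sequence of times. Jitomirskaya and Zhang \cite{JZ} made this quantitative. They proved lower bounds of the form $1-C\Lambda/\beta$, where $\Lambda$ bounds the growth rate of the transfer matrices and $C$ is a large absolute constant. Such bounds give no information near the transition.

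\item Jitomirskaya, Liu and Tcheremchantsev \cite{JLT} obtained the first estimate that sees the transition. For the almost Mathieu operator with non-resonant phase, they bounded the packing dimension above by $2(1-\log\lambda/\beta)_+$.
\end{itemize}
The closest results to ours are \cite{JZ} and \cite{JLT}. Theorems \ref{thm:lower} and \ref{thm:upper} close the gap between them. We know of no earlier exact value in $(0,1)$ of either exponent for an analytic quasi-periodic operator.

Put $\xi=\|q\omega\|$. There are three difficulties.
\begin{enumerate}
\item When $\beta>L$, a wave packet spreads over about $e^{-Lq}/\xi$ periods of length $q$. Over that distance the potential changes by much more than the energy resolution $\xi$, so it cannot be replaced by one periodic potential. We use instead an exact three-term relation between consecutive periods, whose coefficient is a slowly varying trace. It has an approximately conserved quadratic form up to the optimal distance.

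\item The upper bound is needed at all times, including those before the packet reaches its maximal width. We compare with periodic operators only at a distance from the real axis of about one band width. Harnack's inequality then carries the estimate down to the height $1/T$, with exactly the loss that \eqref{def:X} requires.

\item Without evenness, and for $\kappa>1$, no symmetry pairs up the zeros of the periodic trace. We show that at a typical phase every band moves with a slope that is not exponentially small. This leaves at most $\kappa$ bands near a given energy.
\end{enumerate}

\subsection{Related results and borrowed ideas}
For the almost Mathieu operator, the location of the transition was found by Avila, You and Zhou \cite{AYZ} and by Jitomirskaya and Liu \cite{JL}. Han \cite{Han}, building on \cite{HS}, proved localization on $\mathcal S_1\cap\{L>\beta\}$ for even potentials. Ge and Jitomirskaya \cite{GJ} proved the transition for almost every phase without evenness. At resonant phases the threshold can be different, see \cite{Liu}.

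Lemma \ref{lem:zeros} is Han's description of the zeros of the periodic trace \cite{Han}, which goes back to Avila \cite{Av}. We reprove it for all accelerations and for complex energies. The three-term relation is Gordon's use of the Cayley--Hamilton theorem \cite{Go}, and its operator form is an approximate version of the magic formula of Damanik, Killip and Simon \cite{DKS}. The quadratic form comes from the classical treatment of recurrences with coefficients of bounded variation. Bounding resolvents by transfer matrices, and the argument of Sec.~\ref{sec:weak}, follow \cite{JLa,DT,JM}. The passage from Theorem \ref{thm:lower}(a) to (b) is Guarneri's argument \cite{Gu}, in the form given in \cite{La}.

Constants $C,c>0$ may depend on all fixed data, but not on $T$ or $q$. We often write $\mu$ for $\mu_\theta$.

Sec.~\ref{sec:pre} collects preliminaries. Sec.~\ref{sec:overview} reduces Theorem \ref{thm:upper} to a resolvent estimate. That estimate is proved for weak Liouville scales in Sec.~\ref{sec:weak} and for strong ones in Sec.~\ref{sec:strong}. Sec.~\ref{sec:lower} proves Theorem \ref{thm:lower}.

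\section{Preliminaries}\label{sec:pre}

\subsection{Continued fractions and the function $X_\Lambda$}
The convergents $p_n/q_n$ of $\omega$ satisfy
\begin{equation}\label{eq:cf}
\frac1{2q_{n+1}}<|q_n\omega-p_n|<\frac1{q_{n+1}},\qquad \|q_n\omega\|=\min_{1\le q<q_{n+1}}\|q\omega\| .
\end{equation}

\begin{lemma}\label{lem:X}
The function $X_\Lambda(T)$ is nondecreasing in $T$ and is at most $T$. For $0<\Lambda\le\Lambda'$,
\begin{equation}\label{eq:Xcont}
X_{\Lambda'}(T)\le X_\Lambda(T)\le T^{(\Lambda'-\Lambda)/\Lambda}X_{\Lambda'}(T).
\end{equation}
As $T\to\infty$, the ratio $\log X_\Lambda(T)/\log T$ has upper limit $(1-\Lambda/\beta)_+$ and lower limit $0$.
\end{lemma}
\begin{proof}
A term in \eqref{def:X} exceeds $1$ only if $q\le\Lambda^{-1}\log T$, which gives \eqref{eq:Xcont}. Each term is bounded in $T$. If a term ever exceeds $1$, its logarithm divided by $\log T$ is largest at $T=\|q\omega\|^{-1}$, where it equals $1-\Lambda q/\log\|q\omega\|^{-1}$. This gives the upper limit. Finally, $X_\Lambda(e^{\Lambda q_n})\le2q_n$ by \eqref{eq:cf}.
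\end{proof}

\subsection{Transfer matrices}
Let
\[
M_k(z,x)=\prod_{m=k-1}^{0}\begin{pmatrix}z-v(x+m\omega)&-1\\1&0\end{pmatrix},\qquad
L(z)=\inf_k\frac1k\int\log\|M_k(z,x)\|\,dx .
\]
The matrix $M_k(z,\theta+m\omega)$ sends $(u_m,u_{m-1})$ to $(u_{m+k},u_{m+k-1})$ for every solution of $Hu=zu$. The function $L$ is upper semicontinuous. For analytic $v$ on $\T$ it is continuous in $E$ \cite{BJ}. The Thouless formula gives $L(E+i\eta)\ge L(E)$.

\begin{lemma}\label{lem:furman}
Let $v$ be continuous on $\T^d$, let the shift by $\omega$ be minimal, and let $\Lambda>L(E_0)$. Then $\|M_k(z,x)\|\le Ce^{\Lambda k}$ for all $k$ and $x$, uniformly for $z$ in a complex neighborhood of $E_0$. The same bound holds for all frequencies close to $\omega$ and all potentials uniformly close to $v$.
\end{lemma}
\begin{proof}
By Furman's theorem \cite{Fu}, $\sup_x\|M_{k_0}(E_0,x)\|<e^{\Lambda k_0}$ for some $k_0$. This inequality survives small perturbations, and the norm is submultiplicative.
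\end{proof}

\subsection{Acceleration}
Let $L(E,y)$ be the Lyapunov exponent at the phase $x+iy$. We use the following facts from \cite{Av}.
\begin{itemize}
\item The function $L(E,\cdot)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. Its right slope at $0$ is $2\pi\kappa(E)$, and $\kappa$ is upper semicontinuous.
\item If $L(E,y)>0$, the cocycle at height $y$ is uniformly hyperbolic exactly when $L(E,\cdot)$ is affine near $y$.
\end{itemize}
In particular, $\kappa\ge1$ on $\Sigma\cap\{L>0\}$. For the almost Mathieu operator with $\lambda>1$, one has $L=\log\lambda$ and $\kappa=1$ on $\Sigma$.

\subsection{Floquet matrices}\label{sec:floquet}
Given $V=(V_0,\dots,V_{k-1})$ with $k\ge3$, let $\mathcal J(V)$ be the matrix with diagonal $V$, ones next to the diagonal, and $i,-i$ in the two off-diagonal corners. Then $\det(z-\mathcal J(V))$ is the trace of the transfer matrix of $V$. If $V$ is real, $\mathcal J(V)$ is Hermitian with simple eigenvalues. See \cite[Chapter 7]{Te}.

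\subsection{Green's function and barriers}
Write $G(m,a;z)=\langle\delta_m,(H-z)^{-1}\delta_a\rangle$. We call an interval $[m_1-1,m_2]$ with $m_1<m_2$ a \emph{$\Gamma$-barrier} at $z$ if
\[
\|M_{m_2-m_1}(z,\theta+m_1\omega)\|\ge\Gamma .
\]

\begin{lemma}\label{lem:barrier}
Let $\eta=\im z>0$. If there are $N$ disjoint $\Gamma$-barriers strictly between $a$ and $m$, then
\[
|G(m,a;z)|\le\eta^{-1}\big(4\eta^{-2}/\Gamma\big)^N .
\]
\end{lemma}
\begin{proof}
By symmetry assume $a<m$. Let $u^+$ be the solution that is square summable at $+\infty$. It has no zeros, and $G(m,a)=G(a,a)u^+_m/u^+_a$. After splitting this ratio into $N$ factors, it suffices to prove $|u^+_l/u^+_c|\le4\eta^{-2}/\Gamma$ when $(c,l]$ contains one barrier $[m_1-1,m_2]$.

Let $u^-$ be a nonzero solution with $u^-_c=0$, and let $W$ be the Wronskian of $u^\pm$. The Green's function of the half-line $(c,\infty)$ is $G^c(k,k')=u^-_ku^+_{k'}/W$ for $k\le k'$. It is bounded by $\eta^{-1}$, and $|G^c(c+1,l)|=|u_l^+/u^+_c|$.

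The entries of the transfer matrix across the barrier are $\pm(u^-_ku^+_{k'}-u^+_ku^-_{k'})/W$, with $k\in\{m_1-1,m_1\}$ and $k'\in\{m_2-1,m_2\}$. The product of such an entry with $G^c(c+1,l)$ is
\[
\pm\big(G^c(k,k')G^c(c+1,l)-G^c(c+1,k)G^c(k',l)\big),
\]
which has modulus at most $2\eta^{-2}$. Hence $\Gamma\,|G^c(c+1,l)|\le4\eta^{-2}$.
\end{proof}

\section{An overview of the proof}\label{sec:overview}
The following picture is only motivation. On the scale $q$, the operator looks like a chain of wells at distance $q$ from each other. Neighboring wells are coupled with strength $e^{-Lq}$ and detuned by $\|q\omega\|$, as in a constant electric field. A particle in such a chain moves with velocity $e^{-Lq}$, until the field turns it back at time $\|q\omega\|^{-1}$. This is \eqref{def:X}.

Theorem \ref{thm:main} follows from Theorems \ref{thm:upper} and \ref{thm:lower}, by letting the parameter $\Lambda$ in the latter decrease and using \eqref{eq:Xcont}. In this section we derive Theorem \ref{thm:upper} from the next estimate. Non-resonance is defined in Definition \ref{def:nonres}. Lemma \ref{lem:nonres} verifies it for all the phases in Theorem \ref{thm:upper}.

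\begin{theorem}\label{thm:green}
Let $E_0\in\Sigma$ with $L(E_0)>0$, let $\theta$ be non-resonant at $E_0$, and put $\Lambda_0=L(E_0)/\kappa(E_0)$. For all $\delta\in(0,1)$ and $A\ge1$ there are $r_0,T_0>0$ such that
\[
|G(m,a;E+i/T)|\le T^{-A}
\]
whenever $T\ge T_0$, $|E-E_0|\le r_0$, $a\in\{-1,0\}$ and $|m|\ge T^\delta X_{\Lambda_0}(T)$.
\end{theorem}

To prove it, we choose $n$ with
\begin{equation}\label{eq:scale}
q_n\le T^{\delta/2}<q_{n+1}.
\end{equation}
Then $n\to\infty$ as $T\to\infty$. A constant $B=B(E_0,A)$ is fixed in Sec.~\ref{sec:weak}. We call the scale \emph{weak Liouville} if $q_n\ge B\log T$, and \emph{strong Liouville} otherwise. In the second case $q_{n+1}>e^{\delta q_n/(2B)}$.

\subsection{Proof of Theorem \ref{thm:upper}(b)}
Fix $\delta$ and an integer $A>p+1$. Cover $\Sigma_f$ by finitely many intervals $(E_0-r_0,E_0+r_0)$ from Theorem \ref{thm:green}, with $E_0\in\Sigma_f$. For each of them $X_{\Lambda_0}\le X_\Lambda$. By a partition of unity, $f(H)$ is a finite sum of operators $g(H)$, with $g$ smooth and supported in one such interval.

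Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
\tilde g(E+i\eta)=\chi(T\eta)\sum_{l\le A}g^{(l)}(E)\frac{(i\eta)^l}{l!}.
\]
The Helffer--Sj\"ostrand formula \cite[Section 2.2]{Da} gives
\[
\langle\delta_m,e^{-itH}g(H)\delta_a\rangle=\frac1\pi\int_\C\bar\partial\tilde g(z)\,e^{-itz}\,G(m,a;z)\,dE\,d\eta .
\]
For $|t|\le T$ we have $|e^{-itz}|\le e^2$ on the support of $\tilde g$, and
\[
|\bar\partial\tilde g|\le C|\eta|^A+CT\,\mathbf 1_{\{1/T\le|\eta|\le2/T\}} .
\]
For the first term use $|G|\le|\eta|^{-1}$. For the second use Theorem \ref{thm:green} with $1/|\eta|$ in place of $T$, together with complex conjugation. We obtain
\[
|\langle\delta_m,e^{-itH}f(H)\delta_a\rangle|\le CT^{-A}\quad\text{for }|t|\le T,\ |m|\ge T^\delta X_\Lambda(T).
\]
If $|m|\ge T^2$, the same estimate with $|m|^{1/2}$ in place of $T$ gives the bound $C|m|^{-A/2}$.

So the sites $|m|\ge T^\delta X_\Lambda(T)$ contribute $O(1)$ to the $p$-th moment at every time $|t|\le T$. The other sites contribute at most $CT^{p\delta}X_\Lambda(T)^p$. Since $\delta$ is arbitrary, (b) follows, even without averaging in time. \qed

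\subsection{Proof of Theorem \ref{thm:upper}(a)}
Apply Theorem \ref{thm:green} with $A=2$. Let $I=[E_0-r_0/2,E_0+r_0/2]$ and $R=\lceil T^\delta X_{\Lambda_0}(T)\rceil$. Let $G_R$ be the Green's function of the restriction of $H$ to $[-R,R]$. By the resolvent identity,
\[
|G(a,a;E+i/T)-G_R(a,a;E+i/T)|\le2/T\quad\text{for }|E-E_0|\le r_0 .
\]

Let $\mathcal U$ be the $T^{\delta-1}$-neighborhood of the $2R+1$ eigenvalues of this restriction. Let $S$ be the $T^{-1}$-neighborhood of $I\setminus\mathcal U$. For large $T$, the set $S$ stays at distance $T^{\delta-1}/2$ from those eigenvalues. Therefore
\[
\mu(I\setminus\mathcal U)\le\frac2\pi\sum_a\int_S\im G(a,a;E+i/T)\,dE\le CT^{-\delta}.
\]
Cover $\mathcal U$ by $CRT^\delta$ intervals of length $1/T$. Those of $\mu$-measure less than $T^{-2\delta}/R$ have total measure at most $CT^{-\delta}$. By Borel--Cantelli along $T=2^l$, $\mu$-almost every $E\in I$ satisfies
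\[
\mu([E-T^{-1},E+T^{-1}])\ge cT^{-3\delta}/X_{\Lambda_0}(T)\quad\text{for all large }T .
\]

For each value of $\kappa$, cover the corresponding stratum by countably many such intervals, centered in that stratum. Take them so short that $L\le(1+\delta)L(E_0)$ on $I$. By \eqref{eq:Xcont} we may then replace $\Lambda_0$ by $L(E)/\kappa(E)$, at the cost of a factor $T^{-\delta}$. Let $\delta\to0$ along a sequence. \qed

\section{Weak Liouville scales}\label{sec:weak}
In this section and the next, $E_0$ is as in Theorem \ref{thm:green}, $L_0=L(E_0)$, $\kappa=\kappa(E_0)$ and $q=q_n$.

\begin{lemma}\label{lem:short}
There are $c_0,r>0$ with the following property. For large $n$, $|\re z-E_0|\le r$ and $0\le\im z\le1$, every interval of $2q+2$ sites contains an $e^{c_0q}$-barrier at $z$.
\end{lemma}
\begin{proof}
Choose $r$ so that $L(z)\ge L_0/2$ for all such $z$. We have $1\le\|M_k\|\le e^{C_1k}$. Hence the function $g(x)=\|M_k(z,x)\|_{\rm HS}^2$ is at least $e^{kL_0/2}$ on a set of measure at least $c_1=L_0/(4C_1)$.

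The function $g$ extends holomorphically to a fixed strip, with bound $e^{Ck}$. So it is within $1$ of a real trigonometric polynomial $g_1$ of degree at most $C_2k$, where we take $C_2\ge1$. The set $\{g_1>e^{kL_0/2}-2\}$ has at most $C_2k$ components, and so contains an interval of length $c_1/(C_2k)$. On this interval $\|M_k\|\ge e^{kL_0/4}/2$ for large $k$.

Take $k=\lfloor c_1q/(3C_2)\rfloor$. The interval then has length at least $3/q$. By \eqref{eq:cf}, it contains one of any $q$ consecutive points of an orbit.
\end{proof}

Set $B=(A+4)/c_0$. On a weak Liouville scale $e^{c_0q}\ge T^{A+4}$. There is such a barrier on each side of $\{-1,0\}$, within distance $3q<T^\delta$. Lemma \ref{lem:barrier} with $N=1$ gives $|G(m,a;E+i/T)|\le4T^{-A-1}$. This proves Theorem \ref{thm:green} for these scales.

\section{Strong Liouville scales}\label{sec:strong}
Let $v_q$ be the Fourier series of $v$ truncated at degree $q^2$. Then $|v-v_q|\le Ce^{-cq^2}$ on a fixed strip. The truncation serves only to make Bezout's theorem available.

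Let $\Delta(z,x)$ be the trace of the $q$-step transfer matrix of the periodic potential $m\mapsto v_q(x+mp_n/q)$. It is $1/q$-periodic in $x$. By Sec.~\ref{sec:floquet}, for real $x$,
\begin{equation}\label{eq:factor}
\Delta(z,x)=\prod_{l=1}^q\big(z-E_l(x)\big),\qquad E_1(x)<\dots<E_q(x).
\end{equation}
The functions $E_l$ are real analytic and $1/q$-periodic, and $|E_l'|\le C$. We write $d(x,x')$ for the distance in $\C/q^{-1}\Z$, and put
\[
K=e^{L_0q},\qquad \xi=\|q\omega\| .
\]

\subsection{Zeros of the periodic trace}

\begin{lemma}\label{lem:zeros}
There is $y_0>0$ such that for every $\epsilon>0$ there is $r>0$ with the following property. Let $n$ be large, $z\in\C$ and $|z-E_0|\le r$. Then $\Delta(z,\cdot)$ has exactly $2\kappa$ zeros $x_1,\dots,x_{2\kappa}$ modulo $1/q$ in the strip $|\im x|<y_0$, counted with multiplicity. For real $x$,
\begin{equation}\label{eq:zeros}
|\Delta(z,x)|\ge Ke^{-\epsilon q}\prod_{i=1}^{2\kappa}d(x,x_i),\qquad |\partial_z\Delta(z,x)|\le Ke^{\epsilon q}.
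\end{equation}
\end{lemma}
\begin{proof}
The second bound follows from Lemma \ref{lem:furman} and Cauchy's estimate.

Choose $y_0$ so that $L(E_0,y)=L_0+2\pi\kappa|y|$ for $|y|\le3y_0$. The cocycles at the heights $y_0\le|y|\le2y_0$ are uniformly hyperbolic. This persists under small changes of the frequency, the energy and the potential, and the unstable direction varies continuously.

For the frequency $p_n/q$, let $\lambda$ be the expanding eigenvalue of the $q$-step matrix. Then $q^{-1}\log|\lambda|$ is the average, over $x+q^{-1}\Z$, of the logarithm of the one-step expansion along the unstable direction. This is a Riemann sum. As $\Delta=\lambda+\lambda^{-1}$, we get
\begin{equation}\label{eq:boundary}
q^{-1}\log|\Delta(z,x+iy)|=L_0+2\pi\kappa|y|+o(1)\qquad(n\to\infty,\ z\to E_0),
\end{equation}
uniformly for real $x$ and $y_0\le|y|\le2y_0$.

In these two zero-free strips, $\int_\T\log|\Delta(z,x+iy)|\,dx$ is affine in $y$, with slope in $2\pi q\Z$. By \eqref{eq:boundary} the slopes are $\pm2\pi q\kappa$. Jensen's formula now gives $2\kappa$ zeros per period.

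Write $\Delta=U\prod_i2\sin\pi q(x-x_i)$, so that $U$ has no zeros in $|\im x|\le2y_0$. On the lines $\im x=\pm2y_0$, \eqref{eq:boundary} gives
\[
q^{-1}\log|U|=L_0\pm\pi\sum_i\im x_i+o(1).
\]
By the maximum principle, the harmonic function $q^{-1}\log|U|$ is within $o(1)$ of the affine function of $\im x$ with these boundary values. So it equals $L_0+o(1)$ on $\R$. Finally, $|2\sin\pi q(x-x_i)|\ge d(x,x_i)$.
\end{proof}

\subsection{Non-resonant phases}

\begin{definition}\label{def:nonres}
The phase $\theta$ is \emph{non-resonant at $E_0$} if for every $\epsilon>0$ there is $r>0$ such that, for all large $n$ with $\xi\le e^{-2\epsilon q}$ and all $l$,
\begin{equation}\label{eq:nonres}
|x-\theta|\le e^{-\epsilon q}\ \text{ and }\ |E_l(x)-E_0|\le r\quad\Longrightarrow\quad|E_l'(x)|\ge e^{-\epsilon q}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:nonres}
Almost every $\theta$ is non-resonant at every point of $\Sigma\cap\{L>0\}$. If $v$ is even, every $\theta\in\Theta$ is non-resonant at every point of $\mathcal S_1$.
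\end{lemma}
\begin{proof}
Fix $E_0$ and $\epsilon$. Put $\gamma=e^{-\epsilon q}$ and $t=\gamma^{1/(2\kappa+3)}$. Let $r$ be given by Lemma \ref{lem:zeros} for $\epsilon/(2\kappa+3)$.

A point $x$ with $E_l'(x)=\pm\gamma$ gives a solution of the system
\[
\Delta=0,\qquad \partial_x\Delta\pm\gamma\,\partial_z\Delta=0 .
\]
After clearing denominators, these are polynomial equations of degree at most $3q^3$ in $(z,e^{2\pi ix})$. The solution is isolated. Otherwise $E_l'$ would be identically $\pm\gamma$, which is impossible for a periodic function. By Bezout's theorem, the sets $\{x\in\T:|E_l'(x)|<\gamma\}$, $1\le l\le q$, have at most $Cq^6$ components in total.

Suppose that one of these components contains a point at which $E:=E_l(x)$ satisfies $|E-E_0|\le r/2$. Throughout the component $|E_l-E|\le\gamma$, and hence $|\Delta(E,\cdot)|\le K\gamma/t$. By \eqref{eq:zeros}, $\prod_id(\cdot,x_i)\le t^{2\kappa+1}$ there. So the component lies within distance $t$ of a set of $2\kappa q$ points.

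Consequently \eqref{eq:nonres}, with $r/2$ in place of $r$, fails only for a set of $\theta$ of measure at most $Cq^7t$. This is summable in $n$. Countably many intervals $(E_0-r/2,E_0+r/2)$ cover $\Sigma\cap\{L>0\}$, and it suffices to treat a sequence $\epsilon\to0$. This proves the first claim.

Now let $v$ be even, $\kappa=1$ and $\theta\in\Theta$. If only finitely many $n$ satisfy $\xi\le e^{-2\epsilon q}$, there is nothing to prove. Otherwise $\beta>0$, and then $\theta\in\Theta$ rules out $2\theta\in\Z+\omega\Z$. Thus $\|2\theta+k\omega\|\ge ce^{-\epsilon|k|/8}$ for all $k$. For $|x-\theta|\le e^{-\epsilon q}$ we get
\[
d(x,-x)\ge\min_{|k|\le q}\|2\theta+k\omega\|-\xi-2e^{-\epsilon q}\ge e^{-\epsilon q/4}.
\]
The trace does not change when a periodic potential is reflected, so $\Delta(z,-x)=\Delta(z,x)$. The two zeros of $\Delta(E_l(x),\cdot)$ are therefore $\pm x$. Applying \eqref{eq:zeros} with $\epsilon/4$, we find
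\[
|E_l'(x)|=|\partial_x\Delta|/|\partial_z\Delta|\ge e^{-\epsilon q/2}\,d(x,-x)\ge e^{-\epsilon q}.\qedhere
\]
\end{proof}

\subsection{Barriers on a strong Liouville scale}
From now on $\theta$ is non-resonant at $E_0$, $T$ is large, and $q<B\log T$. By \eqref{eq:scale}, $\xi<T^{-\delta/2}$. Fix
\[
\epsilon=\min\Big(\frac{\Lambda_0}{12},\frac{\delta}{48B}\Big),
\]
and let $r$ be admissible both in Lemma \ref{lem:zeros} and in \eqref{eq:nonres}. Put
\[
s=e^{-\epsilon q},\qquad b=e^{-\Lambda_0q}=K^{-1/\kappa},\qquad k=\lceil\log^2T\rceil,\qquad h=\max\big(bs^{-9},\ k^2\xi/s\big).
\]
Our choices give $s^{-12}\le T^{\delta/4}$, $b\le s^{12}$ and $k^2\xi\le s^{12}$. In particular \eqref{eq:nonres} applies, and
\begin{equation}\label{eq:h}
h\le s^3 .
\end{equation}
Write $\rho(z,x)=\min_l|z-E_l(x)|$. Given a real $E$, call an index $l$ \emph{near} if $|E_l(x)-E|\le s^2/4$ for some $x$ with $|x-\theta|\le s/4$.

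\begin{lemma}\label{lem:near}
Let $|E-E_0|\le r/2$. There are at most $\kappa$ near indices. For each of them, $|E_l'|\ge s$ on $[\theta-s,\theta+s]$. If $z=E+i\eta$, $\eta\ge0$ and $|x-\theta|\le s/4$, then
\begin{equation}\label{eq:lowerDelta}
|\Delta(z,x)|\ge Ks^{8\kappa}\min\big(1,\rho(z,x)\big)^\kappa .
\end{equation}
\end{lemma}
\begin{proof}
Let $l$ be near. Since $|E_l'|\le C$, we have $|E_l-E_0|\le r$ on $[\theta-s,\theta+s]$. So $|E_l'|\ge s$ there, by \eqref{eq:nonres}. It follows that $E_l$ takes values on both sides of $E$. Being periodic, it takes the value $E$ at least twice per period. Different indices give different zeros of $\Delta(E,\cdot)$, and there are only $2\kappa$ zeros. Hence at most $\kappa$ indices are near.

Let $z'=E+is^3$, and let $x_i$ be a zero of $\Delta(z',\cdot)$, translated so that $|x-x_i|=d(x,x_i)$. Then $z'$ is an eigenvalue of the Floquet matrix at $x_i$. That matrix is within $Cd(x,x_i)$ of the Hermitian one at $x$. Thus $d(x,x_i)\ge s^3/C$, and \eqref{eq:zeros} gives
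\[
|\Delta(z',x)|\ge2Ks^{8\kappa}.
\]
By \eqref{eq:factor}, $|\Delta(E+i\eta,x)|$ increases with $\eta$. This settles the case $\eta\ge s^3$.

For $\eta<s^3$, compare the factors of \eqref{eq:factor} at $z$ and at $z'$. If $l$ is not near, then $|z-E_l|\ge(1-4s)|z'-E_l|$, and $(1-4s)^q\ge1/2$. If $l$ is near, then $|z'-E_l|\le1$ and $|z-E_l|\ge\rho(z,x)$. This proves \eqref{eq:lowerDelta}.
\end{proof}

Let $\theta_j=\theta+j(q\omega-p_n)$. Modulo $1$, this is the phase at the site $jq$.

\begin{lemma}\label{lem:block}
Let $z=E+i\eta$ with $|E-E_0|\le r/4$ and $0\le\eta\le1$. If $|j|\xi\le s/4$ and $\rho(z,\theta_j)\ge2h$, then $[jq-1,(j+k)q]$ is a $2^{k-2}$-barrier at $z$.
\end{lemma}
\begin{proof}
Let $\Delta^0$ be the $q$-step trace for the untruncated periodic potential $V^0_m=v(\theta_j+mp_n/q)$. On bounded sets $|\Delta^0-\Delta(\cdot,\theta_j)|\le e^{Cq-cq^2}\le1$.

Let $\zeta$ be either $z$ or a real number within distance $h$ of $z$. Then $\rho(\zeta,\theta_j)\ge h\ge bs^{-9}$. By \eqref{eq:lowerDelta}, $|\Delta(\zeta,\theta_j)|\ge s^{-\kappa}\ge5$, and so $|\Delta^0(\zeta)|\ge4$.

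Now consider $V^0$ on $kq$ sites. The eigenvalues of $\mathcal J(V^0)$ lie in the real set $\{|\Delta^0|\le2\}$, and hence at distance at least $h$ from $z$. The $q$-step matrix at $z$ has an eigenvalue of modulus at least $3$. Therefore
\[
|\det(z-\mathcal J(V^0))|\ge3^k-1\ge2^k .
\]
On the same sites, the true potential $V_m=v(\theta_j+m\omega)$ differs from $V^0$ by at most $Ck\xi\le h/(2kq)$. By the min-max principle, the same bound holds for the ordered eigenvalues of $\mathcal J(V)$ and $\mathcal J(V^0)$. Thus
\[
|\tr M_{kq}(z,\theta_j)|=|\det(z-\mathcal J(V))|\ge\Big(1-\frac1{2kq}\Big)^{kq}2^k\ge2^{k-1}.\qedhere
\]
\end{proof}

\subsection{Decay of the Green's function}
We now finish the proof of Theorem \ref{thm:green}. Let $|E-E_0|\le r/4$, $X=X_{\Lambda_0}(T)$ and $Y=\min(T,\xi^{-1})$. Since $X\ge\max(1,bY)$,
\begin{equation}\label{eq:hY}
hY\le k^2s^{-9}X .
\end{equation}

\underline{Case 1.} Suppose $T>1/(k\xi)$. Let $J=\lceil6\kappa h/(s\xi)\rceil$. Then $J>k$, and $2J\xi\le s/4$ by \eqref{eq:h}.

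Consider the integers $J<j\le2J$. An index that is not near satisfies $|E_l(\theta_j)-E|>s^2/4\ge2h$ for all of them. By the slope bound in Lemma \ref{lem:near}, a near index satisfies $|E_l(\theta_j)-E|<2h$ for at most $5h/(s\xi)$ of them. Hence some $j$ in this range has
\[
\rho(E+i/T,\theta_j)\ge\rho(E,\theta_j)\ge2h .
\]
The same is true in the range $-2J\le j<-J$. Lemmas \ref{lem:block} and \ref{lem:barrier} give
\[
|G(m,a;E+i/T)|\le16\,T^3\,2^{-k}\le T^{-A}\quad\text{for }|m|\ge4Jq .
\]
In this case $\xi^{-1}\le kY$. So by \eqref{eq:hY}, $4Jq\le Ck^3qs^{-10}X\le T^\delta X$, as required.

\underline{Case 2.} Suppose $T\le1/(k\xi)$, so that $Y=T$. Let
\[
N=\lceil hT\rceil,\qquad \eta_0=\max(2h,1/T),\qquad z_0=E+i\eta_0 .
\]
Then $\rho(z_0,x)\ge2h$ for every real $x$. Also $2kN\xi\le4h\le s/4$. Lemma \ref{lem:block} therefore applies at $z_0$ for $j=\pm2k,\pm4k,\dots,\pm2Nk$. This gives $N$ disjoint barriers on each side of the origin. Since $h^{-1}\le b^{-1}\le T^{B\Lambda_0}$, Lemma \ref{lem:barrier} yields
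\[
|G(m,a;z_0)|\le h^{-1}\big(16h^{-2}2^{-k}\big)^N\le2^{-kN/2}\quad\text{for }|m|\ge4kNq .
\]

The Weyl solutions do not vanish in the upper half-plane, and so neither does $G(m,a;\cdot)$. Hence
\[
u(z)=\log(2T)-\log|G(m,a;z)|
\]
is a positive harmonic function on $\{\im z>1/(2T)\}$. As $T\eta_0\le2N$, Harnack's inequality in this half-plane gives
\[
u(E+i/T)\ge\frac{u(z_0)}{2T\eta_0}\ge\frac{k\log2}{8}.
\]
Thus $|G(m,a;E+i/T)|\le2T\,2^{-k/8}\le T^{-A}$. By \eqref{eq:hY}, $4kNq\le Ck^3qs^{-9}X\le T^\delta X$.

This completes the proof of Theorem \ref{thm:green}, and with it that of Theorem \ref{thm:upper}. \qed

\section{Spreading at every phase}\label{sec:lower}
In this section $v$ is Lipschitz on $\T^d$, $\theta$ is arbitrary, and we prove Theorem \ref{thm:lower}.

\subsection{A three-term relation between periods}
Fix $E_0$ and $\Lambda>L(E_0)$. Choose $\epsilon>0$ with $\Lambda-5\epsilon>L(E_0)$. For an integer $q$ we now put
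\[
\xi=\|q\omega\|,\qquad K=e^{(\Lambda-4\epsilon)q},\qquad J=\lfloor e^{\epsilon q}\rfloor,\qquad\sigma=\frac1{4J^2}.
\]
By Lemma \ref{lem:furman} and telescoping, there is an open disc $D$ centered at $E_0$ such that, for large $q$,
\begin{equation}\label{eq:tele}
\|M_q(z,x)-M_q(z',x')\|\le\tfrac12K\big(|z-z'|+\|x-x'\|\big),\qquad z,z'\in D .
\end{equation}
Let $I\subset D$ be a compact interval centered at $E_0$. Call $q$ \emph{resonant} if $\xi\le e^{-\Lambda q}$, in which case $K\xi\le J^{-4}$. Below, $q$ is large and resonant.

Let $A_j(z)=M_q(z,\theta+jq\omega)$ and $\tau_j=\tr A_j$. For a solution of $Hu=zu$, the vectors $\Phi_j=(u_{jq},u_{jq-1})^T$ satisfy $\Phi_{j+1}=A_j\Phi_j$. Since $A_j+A_j^{-1}=\tau_j\,\mathrm{Id}$,
\begin{equation}\label{eq:three}
\Phi_{j+1}+\Phi_{j-1}=(\tau_j+\mathcal E_j)\Phi_j,\qquad\mathcal E_j=A_{j-1}^{-1}-A_j^{-1}.
\end{equation}
On $\mathrm{SL}(2,\C)$, inversion is the restriction of a linear isometry. So by \eqref{eq:tele}, on $D$,
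\begin{equation}\label{eq:slow}
\|\mathcal E_j\|\le K\xi,\qquad|\tau_j-\tau_{j-1}|\le K\xi,\qquad|\tau_j(z)-\tau_j(z')|\le K|z-z'| .
\end{equation}

\subsection{Most energies are elliptic}

\begin{lemma}\label{lem:edge}
We have $\mu(\{E\in I:|\tau_0(E)|>2-\sigma\})\le C/J$.
\end{lemma}
\begin{proof}
The vectors $\delta_m$ satisfy $\delta_{m+1}+\delta_{m-1}=(H-v(\theta+m\omega))\delta_m$. Hence \eqref{eq:three} holds for $(\delta_{jq},\delta_{jq-1})^T\in\ell^2\oplus\ell^2$, with the operator $H$ in place of $z$. Let $\mathbf e_j=\chi_I(H)(\delta_{jq},\delta_{jq-1})^T$. By \eqref{eq:slow} and the spectral theorem,
\[
\mathbf e_{j+1}+\mathbf e_{j-1}=\tau_0(H)\mathbf e_j+\mathbf r_j,\qquad\|\mathbf r_j\|\le C(1+|j|)K\xi .
\]

Let $\mathsf T_j$ and $\mathsf U_j$ be the Chebyshev polynomials of the first and second kind, evaluated at $\tau_0/2$. Solving the recurrence gives, for $j\ge1$,
\begin{equation}\label{eq:cheb}
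\frac{\mathbf e_j+\mathbf e_{-j}}2=\mathsf T_j(H)\mathbf e_0+\frac12\mathsf U_{j-1}(H)\mathbf r_0+\sum_{l=1}^{j-1}\mathsf U_{j-1-l}(H)\frac{\mathbf r_l+\mathbf r_{-l}}2 .
\end{equation}
Let $S=\{E\in I:\tau_0(E)>2-\sigma\}$ and $F=J^{-1}\sum_{j=1}^J\mathsf T_j$. On $S$, either $\tau_0\ge2$, or $\tau_0=2\cos t$ with $|t|\le\pi/(4J)$. In both cases $\mathsf T_j\ge1/2$ for $j\le J$, and so $F\ge1/2$. The identity $\mathsf U_l=\sum_{i=0}^l\mathsf T_{|l-2i|}$ then gives $0\le\mathsf U_l\le4JF$ on $S$, for $l<J$.

Average \eqref{eq:cheb} over $1\le j\le J$. By orthogonality of the vectors $\delta_m$, the left side has norm at most $J^{-1/2}$. Applying $(\chi_S/F)(H)$, we obtain
\[
\mu(S)^{1/2}=\|\chi_S(H)\mathbf e_0\|\le C\big(J^{-1/2}+J^3K\xi\big)\le CJ^{-1/2}.
\]
For the set where $\tau_0<-2+\sigma$, replace $\mathbf e_j$ by $(-1)^j\mathbf e_j$.
\end{proof}

\subsection{The spectral measure near an elliptic energy}

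\begin{lemma}\label{lem:elliptic}
If $E\in I$, $|\tau_0(E)|\le2-\sigma$ and $\eta\ge\xi$, then
\[
\mu([E-\eta,E+\eta])\le CK\eta/\sigma^2\le Ce^{\Lambda q}\eta .
\]
\end{lemma}
\begin{proof}
Let $N=\lfloor c\sigma/(K\eta)\rfloor$, with $c$ a small absolute constant. If $N=0$ the claim is trivial, since $\mu(\R)=2$. So let $N\ge1$. Then $z=E+i\eta\in D$.

Fix $a\in\{-1,0\}$, and let $u$ be the solution with $u_m=G(m,a;z)$ for $m\ge a$. Then $\|\Phi_0\|\ge|G(a,a;z)|$. Put $t_j=\tau_j(E)\in\R$. By \eqref{eq:three} and \eqref{eq:slow},
\[
\Phi_{j+1}+\Phi_{j-1}=t_j\Phi_j+R_j,\qquad\|R_j\|\le2K\eta\|\Phi_j\|,
\]
and $|t_j|\le2-\sigma/2$ for $0\le j\le N$. Define
\[
S_j=\|\Phi_j\|^2+\|\Phi_{j+1}\|^2,\qquad Q_j=S_j-t_j\re\langle\Phi_j,\Phi_{j+1}\rangle .
\]
Then $\sigma S_j/4\le Q_j\le2S_j$. A direct computation gives
\[
Q_j-Q_{j-1}=\re\langle\Phi_{j+1}-\Phi_{j-1},R_j\rangle-(t_j-t_{j-1})\re\langle\Phi_{j-1},\Phi_j\rangle .
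\]
Since $\|\Phi_{j+1}\|\le3\|\Phi_j\|+\|\Phi_{j-1}\|$, it follows that
\[
|Q_j-Q_{j-1}|\le CK\eta S_{j-1}\le C\sigma^{-1}K\eta\,Q_{j-1}.
\]
By the choice of $N$, we have $Q_j\ge Q_0/2$ for $j\le N$. Hence $S_j\ge\sigma\|\Phi_0\|^2/16$ for these $j$, and
\[
\frac{|G(a,a;z)|}\eta\ge\frac{\im G(a,a;z)}\eta=\sum_m|G(m,a;z)|^2\ge\frac12\sum_{j=1}^NS_j\ge\frac{N\sigma}{32}|G(a,a;z)|^2 .
\]
So $\eta|G(a,a;z)|\le32/(N\sigma)\le CK\eta/\sigma^2$. It remains to note that
\[
\mu([E-\eta,E+\eta])\le2\eta\sum_a\im G(a,a;z).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
By Lemma \ref{lem:edge} and Borel--Cantelli, $\mu$-almost every $E\in I$ satisfies $|\tau_0(E)|\le2-\sigma$ for all but finitely many resonant $q$. For such $E$ and $q$, Lemma \ref{lem:elliptic} with $\eta=\max(1/T,\xi)$ gives
\[
\mu([E-T^{-1},E+T^{-1}])\le\frac{C}{e^{-\Lambda q}\min(T,\xi^{-1})}\quad\text{for all }T\ge1 .
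\]
The remaining terms in \eqref{def:X} are bounded by a constant depending on $E$. This proves the bound in (a) for $\mu$-almost every $E\in I$. For each rational $\Lambda$, countably many intervals $I$ cover the open set $\{L<\Lambda\}$. Part (a) follows.

For (b), the open set $\{f\neq0,\ L<\Lambda\}$ meets $\Sigma=\operatorname{supp}\mu$. So it has a subset $S$ of positive $\mu$-measure on which (a) holds with a single constant. Choose $a$ so that $\psi_1=\chi_S(H)\psi$ is nonzero, where $\psi=f(H)\delta_a$. The spectral measure $\nu$ of $\psi_1$ gives mass at most $C/X_\Lambda(T)$ to every interval of length $1/T$.

We have $\langle\delta_m,e^{-itH}\psi_1\rangle=\int e^{-itE}g_m\,d\nu$ with $\|g_m\|_{L^2(\nu)}\le1$. Inserting the weight $e^{1-t^2/T^2}$ and using Schur's test, we get
\[
\frac1T\int_0^T|\langle\delta_m,e^{-itH}\psi_1\rangle|^2dt\le C\sup_E\int e^{-T^2(E-E')^2/4}\,d\nu(E')\le\frac{C}{X_\Lambda(T)} .
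\]
Let $P$ be the projection onto the sites with $1+|m|\le cX_\Lambda(T)$. Then
\[
\Big(\frac1T\int_0^T\|Pe^{-itH}\psi\|^2dt\Big)^{1/2}\le C\sqrt c+\|\psi-\psi_1\| .
\]
For small $c$, the right side is a constant strictly less than $\|\psi\|$. So a fixed part of the time-averaged probability lies on the sites with $1+|m|>cX_\Lambda(T)$. This proves (b). \qed

\end{document}
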